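\documentclass[10pt, a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{corP}{Corollary~\ref{cor_P}}
\newtheorem*{corFPT}{Corollary~\ref{cor_FPT}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{alg}{Algorithm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\slex}{\mathsf{slex}}

\title{The fully compressed subgroup membership problem in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a hyperbolic group, and let an element of $G$ and $k$ generators of a subgroup be given by straight-line programs of total size $n$. We show that membership can be decided in polynomial time, with no restriction on $k$, if $G$ is a surface group, a Fuchsian group or one of a family of small cancellation groups. It can be decided in time $(n+f(k))^{O(1)}$ if $G$ is virtually torsion-free and locally quasi-convex, or is the fundamental group of a closed hyperbolic $3$-manifold. The proof is a coarse version of compressed Stallings folding, whose progress is measured by a variant of the Kirchhoff polynomial.
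\end{abstract}

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set $\Sigma$. In the \emph{subgroup membership problem} for $G$ we are given words $w,w_1,\ldots,w_k$ and asked whether $w$ represents an element of $\langle w_1,\ldots,w_k\rangle$. For free groups, Stallings foldings give a fast solution \cite{stallings}. For hyperbolic groups the problem can be undecidable \cite{rips}. It is decidable if $G$ is hyperbolic and \emph{locally quasi-convex}, meaning that all its finitely generated subgroups are quasi-convex \cite{kapovich_96,kmw}, and also if $G$ is a $3$-manifold group \cite{friedl_wilton}. These algorithms are searches that come with no time bound. Polynomial bounds are known under the perimeter conditions of McCammond and Wise \cite{mw_perimeter}, which hold for surface groups.

The words that arise in practice, for instance by iterating automorphisms, are often exponentially long but have short descriptions. Membership in free groups remains in P when the input contains binary powers of letters \cite{gurevich_schupp} or of words \cite{lohrey_21}. In the \emph{fully compressed subgroup membership problem}, all of $w,w_1,\ldots,w_k$ are given by straight-line programs, of total size $n$. Lohrey \cite{lohrey_21} asked whether this is in P for free groups. Building on work of Je\.z \cite{jez}, Linton \cite{linton} solved it in time $n^{O(k)}$; see \cite{kapovich_26} for a recent application. For general hyperbolic groups, Holt, Lohrey and Schleimer \cite{hls} solved the compressed word and conjugacy problems in polynomial time. We know of no such result on fully compressed membership, even for fixed $k\geq2$, in any hyperbolic group that is not virtually free.

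We prove two results. The first places no restriction on the number of generators.

\begin{corP}
The fully compressed subgroup membership problem is in P for every closed hyperbolic surface group and every finitely generated Fuchsian group. More generally, it is in P for every group with a finite index subgroup that has a sparse presentation.
\end{corP}

Sparseness is a small cancellation condition taken from \cite{mw_perimeter}; see Definition \ref{sparse}. It allows an empty set of relators, so Lohrey's original question is a special case. The second result applies much more widely.

\begin{corFPT}
Let $G$ be a virtually torsion-free, locally quasi-convex hyperbolic group, or the fundamental group of a closed hyperbolic $3$-manifold. There is a computable function $f$ such that the fully compressed subgroup membership problem for $G$ is solvable in time $(n+f(k))^{O(1)}$.
\end{corFPT}

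So for these groups the problem is fixed-parameter tractable in $k$, and is in P for each $k$. This appears to be new even for uncompressed words. The examples include all hyperbolic limit groups \cite{dahmani} and all one-relator groups whose relator has primitivity rank different from two \cite{linton_25}. We do not estimate $f$, and we leave open whether it can be taken polynomial for every locally quasi-convex group.

Both results come from Theorem \ref{main}. It says that in any torsion-free hyperbolic group, the compressed problem reduces in polynomial time to computing Stallings graphs for \emph{uncompressed} input of total length polynomial in $k$ alone. The reduction is Algorithm \ref{algorithm}.

The geometric outline is the dichotomy of Kapovich and Weidmann \cite{kapovich_weidmann}, developed further by Weidmann and Weller \cite{weidmann_weller}: a graph carrying a subgroup can be shortened, or contains a short loop, or satisfies a combination theorem like that of Arzhantseva \cite{arzhantseva}. From \cite{linton} we take the idea of folding a long edge onto an already folded graph in one step, and the theorem on maximal prefixes that makes this possible. The main difficulty is to bound the number of such steps, since each one can undo the folding done before it. We use a potential which counts cycle-rooted spanning forests, as in Forman's extension of the matrix-tree theorem \cite{forman}. It plays the part that determinants play in lattice reduction \cite{lll}. We show that it never increases under folding, that it is insensitive to the additive errors of hyperbolic geometry, and that it drops by a definite proportion whenever an edge is folded away.

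\section{Preliminaries}

Until Section \ref{completions}, we fix a torsion-free hyperbolic group $G$ and a finite symmetric generating set $\Sigma$. Let $X$ be the Cayley graph and $d$ its metric. By a point of $X$ we mean an element of $G$. We write $\slex(g)$ for the shortlex word of $g$, and $[x,y]$ for the geodesic labelled by $\slex(x^{-1}y)$. Implied constants depend only on $G$, $\Sigma$ and the constant $\lambda$ of Definition \ref{block}.

\subsection{Hyperbolic geometry}

See \cite{bh} for background. Put $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$. We choose an integer $\delta\geq1$ such that geodesic triangles are $\delta$-thin and, for all points,
\[
(x|y)_z\geq\min\{(x|w)_z,(w|y)_z\}-\delta,\qquad (x|y)_z\leq d(z,[x,y])\leq (x|y)_z+\delta .
\]
The first of these is the \emph{four point inequality}. A \emph{projection} of $x$ to a set $Q$ is a point $p\in Q$ with $d(x,p)\leq d(x,Q)+O(1)$.

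\begin{lma}\label{geometry}
Let $a\geq0$ and let $Q\subset X$ be $\kappa$-quasi-convex.
\begin{enumerate}
\item If $(x_{i-1}|x_{i+1})_{x_i}\leq a$ for $0<i<j$, and $d(x_{i-1},x_i)>2a+2\delta$ for $1<i<j$, then $d(x_0,x_j)\geq\sum_i d(x_{i-1},x_i)-2j(a+\delta)$.
\item If $p\in Q$ and $d(x,p)\leq d(x,Q)+a$, then $(x|y)_p\leq\kappa+a+O(1)$ for all $y\in Q$.
\item If $g\neq1$ and $gQ=Q$, then $d(x,gx)\geq2d(x,Q)-2\kappa-O(1)$ for all $x$.
\end{enumerate}
\end{lma}

\begin{proof}
For (1), we have $(x_0|x_{i+1})_{x_i}\leq a+\delta$ by induction: the previous case gives $(x_0|x_{i-1})_{x_i}>a+\delta$, and the four point inequality applies. For (2), the centre of the triangle $x,p,y$ is within $\kappa+O(1)$ of $Q$ and within $d(x,p)-(x|y)_p+O(1)$ of $x$.

For (3), let $p\in Q$ be nearest to $x$, let $h=d(x,p)$, and let $x_t\in[p,x]$ be at distance $t$ from $p$. Suppose that $u$ preserves $Q$, that $s>\kappa+2\delta$ and that $d(x_t,ux_t)<2(t-s)-4\delta$. We claim that $d(x_s,ux_s)\leq4\delta$. Consider the quadrilateral $p,x_t,ux_t,up$. The side $[p,up]$ lies within $\kappa$ of $Q$, and the side $[x_t,ux_t]$ stays further than $s+2\delta$ from $Q$. So $x_s$ is within $2\delta$ of a point $ux_{s'}$. Then $|s-s'|\leq2\delta$, which proves the claim.

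Let $N$ exceed the size of a ball of radius $4\delta$, and put $s=\kappa+3\delta$ and $t=s+2\delta N+3\delta$. Suppose that $d(x,gx)<2(h-t)-4\delta$. The claim gives $d(x_t,gx_t)\leq4\delta$, so $d(x_t,g^jx_t)\leq4\delta N$ for $1\leq j\leq N$. The claim now gives $d(x_s,g^jx_s)\leq4\delta$ for all these $j$. This is impossible, as $g$ has infinite order.
\end{proof}

\subsection{Compression}

A \emph{straight-line program}, or SLP, is an acyclic context-free grammar producing a single word. Lengths, subwords and longest common prefixes of such words can be computed in polynomial time \cite{lohrey_12}. A \emph{composition system} may also use subwords of earlier non-terminals in its rules, and can be turned into an SLP in polynomial time \cite{hagenah}. A \emph{CDFA} is a finite automaton whose transitions are labelled by SLPs for non-empty words, where distinct transitions leaving a state begin with distinct letters. We use two results on compressed words.

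\begin{thm}[\cite{hls}]\label{hls}
Given an SLP for a word representing $g\in G$, one can compute an SLP for $\slex(g)$ in polynomial time.
\end{thm}

\begin{thm}[{\cite[Theorem 4.2]{linton}}]\label{prefix}
Given a CDFA and an SLP for a word $w$, one can decide in polynomial time whether some prefix of $w$ is accepted, and if so find the length of the longest one.
\end{thm}

Feeding the output of Theorem \ref{hls} back into it repeatedly could make the programs too large. The next lemma avoids this.

\begin{lma}\label{storage}
Start with $\Sigma$ and some elements given by SLPs of total size $n$. Any sequence of $N$ operations of the following kinds can be carried out in time polynomial in $n+N$: form a product, form an inverse, or form the point at a given distance along $[x,y]$.
\end{lma}

\begin{proof}
We store words for all the elements and their inverses in one composition system. Only the last operation needs comment, and we may assume that $x=1$. Let $w$ be the stored word for $y$, and let $y_i$ be the value of its prefix of length $i$. Theorem \ref{hls} gives a temporary SLP for the required point $z$, and lets us compute distances.

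We have $(y_0|y_{|w|})_z=0$. Given an interval $[i,j]$, one of its two halves $[i',j']$ satisfies $(y_{i'}|y_{j'})_z\leq(y_i|y_j)_z+\delta$. By bisection we find $i$ with $d(y_i,z)=O(1+\log|w|)$. We store $z$ as a prefix of $w$ followed by the explicit word $\slex(y_i^{-1}z)$. Each operation multiplies the greatest stored length by $O(1)$. So all stored words have length $2^{O(n+N)}$, and each operation adds polynomially many symbols.
\end{proof}

All the group elements that our algorithms keep will be produced by polynomially many of these operations. Other SLPs are discarded after use.

\subsection{Compressed graphs}

In a graph labelled by elements of $G$, reversing an edge inverts its label. The \emph{value} of a path is the product of its labels. The \emph{group} of a connected graph at a vertex is the set of values of closed paths there. A \emph{$\Sigma$-graph} is a finite graph labelled by letters.

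\begin{defn}\label{block}
Fix $\lambda\geq1$. A \emph{block} is a connected $\Sigma$-graph in which, for every path with value $g$, there is a path of length at most $\lambda\,d(1,g)$ with the same endpoints and value.

A \emph{completion procedure} takes a connected $\Sigma$-graph $Z$ and returns a block $Y$ with the same group, together with a label-preserving map $Z\to Y$. A \emph{run} starts with a one-vertex block and makes a sequence of calls. In each call, $Z$ is made from some of the current blocks by adding at least one edge and possibly some vertices, and $Y$ replaces these blocks. The \emph{cost} $T(N)$ is the greatest time taken by a run that adds at most $N$ edges in all.
\end{defn}

A \emph{rooted graph} is a finite graph with edge lengths $\ell(e)\geq0$ and a possibly empty set of vertices called \emph{roots}. Its \emph{volume} is the sum of the lengths. A \emph{circuit} is an embedded cycle, or an embedded path joining two distinct roots. A \emph{leaf} is a non-root vertex of valence one.

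\begin{defn}
A \emph{compressed graph} is a finite graph $\Gamma$ labelled by elements of $G$, with a family of disjoint subgraphs that are blocks. The other edges are called \emph{arcs}. An arc labelled $g$ has length $d(1,g)$, and we think of it as the geodesic $[1,g]$ for a chosen orientation. The \emph{skeleton} of $\Gamma$ is the rooted graph obtained by collapsing each block to a root.
\end{defn}

Blocks are stored explicitly, and labels of arcs as in Lemma \ref{storage}. Volume, circuits and leaves of $\Gamma$ are those of its skeleton. We allow three moves:
\begin{itemize}
\item subdividing an arc at one of its points;
\item adding or deleting a leaf together with its arc;
\item \emph{sliding} an end of an arc $e$ along a path in $\Gamma-e$, and multiplying the label of $e$ accordingly.
\end{itemize}
Graphs related by these moves are \emph{equivalent}. They are equivalent \emph{relative to} a set of vertices if none of these is deleted. In that case there is a homotopy equivalence between them that fixes the blocks and these vertices, and preserves the values of paths between fixed points.

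Let $\Gamma$ be connected. Its \emph{development} $\wt\Gamma$ is the regular cover corresponding to the normal closure of the closed paths in blocks with trivial value. The deck group is the free product of the groups of the blocks and a free group. Collapsing the lifts of the blocks gives the Bass--Serre tree of this free product. Once the position of one point is chosen, the labels define an equivariant map $\wt\Gamma\to X$. We use the same notation for points and subsets of $\wt\Gamma$ as for their images, and $d$ always refers to $X$. By Definition \ref{block}, the vertex set of each lifted block embeds $\lambda$-bi-Lipschitz in $X$. So it is $\kappa_0$-quasi-convex for a constant $\kappa_0$.

The \emph{route} from $x$ to $y$ in $\wt\Gamma$ follows the geodesic in the tree. It is a sequence of \emph{legs}. These are the arcs or parts of arcs that it crosses and, for each lifted block that it meets, the pair formed by the points of entry and exit. Let $\nu(x,y)$ be the number of legs. Let $\|x,y\|$ be the sum, over all legs, of the distance between the two ends.

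\section{A potential for folding}

In this section $\Gamma$ is a rooted graph. Take commuting variables $\xi_v$, one for each vertex, with $\xi_v^2=0$, and with $\xi_v=0$ if $v$ is a root. Write $\langle P\rangle$ for the coefficient in $P$ of the product of all the non-root variables. Define
\[
P_\Gamma=\prod_{e=uv}\bigl(\ell(e)+\xi_u+\xi_v\bigr),\qquad D(\Gamma)=\langle P_\Gamma\rangle,\qquad D_v(\Gamma)=\langle\xi_vP_\Gamma\rangle .
\]
We call $D(\Gamma)$ the \emph{potential}. It has the following combinatorial meaning. A \emph{choice} assigns to each non-root vertex an incident half-edge, using no edge twice. Its weight is the product of the lengths of the unused edges, and $D(\Gamma)$ is the total weight of all choices. So $D(\Gamma)$ is a polynomial in the lengths with non-negative coefficients. It is homogeneous, of degree the number of edges minus the number of non-root vertices.

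Let $f$ be an edge of length $t$ from $u$ to $v$. Put $A=D(\Gamma-f)$, $B_u=D_u(\Gamma-f)$, $B_v=D_v(\Gamma-f)$ and $C=\langle\xi_u\xi_vP_{\Gamma-f}\rangle$. Expanding the factor of $f$ gives
\begin{equation}\label{edge}
D(\Gamma)=tA+B_u+B_v,\qquad D_u(\Gamma)=tB_u+C,\qquad D_v(\Gamma)=tB_v+C .
\end{equation}

\begin{lma}\label{potential}
\begin{enumerate}
\item $D(\Gamma)$ is unchanged by subdividing an edge, deleting a leaf, or contracting an edge of length zero that is not a circuit.
\item If $u$ and $v$ are joined by a path of length $t$, then $|D_u(\Gamma)-D_v(\Gamma)|\leq tD(\Gamma)$.
\item If $v$ lies in a connected subgraph of volume at most $V$ containing a root or a cycle, then $D_v(\Gamma)\leq VD(\Gamma)$.
\end{enumerate}
\end{lma}

\begin{proof}
The coefficient of $\xi_w$ in $(s+\xi_u+\xi_w)(t+\xi_w+\xi_v)$ is $s+t+\xi_u+\xi_v$, and in $t+\xi_u+\xi_w$ it is $1$. This deals with subdivisions and leaves. Multiplying by $\xi_u+\xi_v$ before extracting the coefficient has the same effect as identifying $\xi_u$ with $\xi_v$. This proves (1). For (2) it suffices to treat one edge, and \eqref{edge} gives $|D_u-D_v|=t|B_u-B_v|\leq tD$.

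For (3), note that $D_v=0$ if $v$ is a root. Suppose that $v$ lies on a cycle of length $c$, with an edge $f$ of length $t$ from $u$ to $v$. Apply (2) to the rest of the cycle, in the graph $\Gamma-f$ with $v$ made a root. This gives $C\leq(c-t)B_v$, so $D_v\leq cB_v\leq cD$. The general case follows from (2).
\end{proof}

The next lemma says that folding does not increase the potential.

\begin{lma}\label{monotone}
Let $\Gamma\to\Gamma'$ be a map of connected rooted graphs that is a bijection on roots and a homotopy equivalence relative to them. Suppose that it sends each edge $e$ to an edge path of length at most $\ell(e)$. Then $D(\Gamma')\leq D(\Gamma)$.
\end{lma}

\begin{proof}
We may lower each $\ell(e)$ to the length of its image. The two potentials have the same degree. So by continuity and scaling we may assume that the lengths in $\Gamma'$ are positive integers. The edges sent to constant paths form a forest with at most one root in each tree, and we contract them. Now subdivide both graphs into unit edges. By \cite{stallings}, the map is a composition of folds followed by an immersion.

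Each fold identifies edges $e=wu$ and $e'=wu'$. Our hypotheses imply that $u$ and $u'$ are distinct and are not both roots. We can perform the fold by replacing $e'$ with an edge of length zero from $u$ to $u'$, and contracting it. In $\Gamma-e'$ we have $D_u\leq D+D_w$ by Lemma \ref{potential}(2). So by \eqref{edge} the potential does not increase. The final immersion is a homotopy equivalence, so it is an embedding, and $\Gamma'$ is obtained from its image by adding leaves.
\end{proof}

Additive errors are harmless when there are no short circuits.

\begin{lma}\label{stable}
Suppose that $\Gamma$ has at most $m$ edges, and that every circuit contains an edge of length at least $\Theta>0$. Then adding $t\geq0$ to every length multiplies $D(\Gamma)$ by at most $\exp(2m^2t/\Theta)$.
\end{lma}

\begin{proof}
The hypothesis persists as lengths grow. So it suffices to prove that $\Theta\,\partial D/\partial\ell(e)\leq2mD$ for each $e$. This is clear if $\ell(e)\geq\Theta$, so assume otherwise.

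The derivative is the total weight of the choices that do not use $e$, with the factor $\ell(e)$ omitted. Fix such a choice. From each end of $e$, follow the chosen edges until reaching a root or closing a cycle. These two paths together with $e$ contain a circuit, so one of them contains an edge $f$ with $\ell(f)\geq\Theta$. Let that path begin $f_1,\ldots,f_j=f$, where $f_i$ is chosen by the vertex $u_i$. Make $u_1$ choose $e$, and make $u_i$ choose $f_{i-1}$ for $1<i\leq j$. The weight of the new choice is $\ell(f)$ times the term we began with. The old choice is determined by the new one and the half-edge of $f$ at $u_j$. So each new choice arises at most $2m$ times.
\end{proof}

Finally we improve Lemma \ref{potential}(2) by a quadratic term. Let $M$ be a subgraph each of whose components contains a root or a cycle. The \emph{core} of a component is what remains after repeatedly deleting leaves. We say that $p$ is \emph{below} $u$ in $M$ if $p$ lies in the core of the component of $u$, or on the path from $u$ to this core.

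\begin{lma}\label{gain}
Suppose that $M$ has at most $\mu$ edges and volume at most $V>0$. If the vertex $p$ is below $u$, at distance $s$ from it in $M$, then
\[
D_p(\Gamma)\leq D_u(\Gamma)+\Bigl(s-\frac{s^2}{2\mu V}\Bigr)D(\Gamma).
\]
\end{lma}

\begin{proof}
Take a shortest path from $u$ to $p$ in $M$, and let $f$ be one of its edges, from $a$ to $b$ and of length $t$. The component of $b$ in $M-f$ contains $a$, a root or a cycle. Indeed, if $f$ is outside the core then this component contains the core, and otherwise we use that the core has no leaves. So $B_b\leq B_a+VA$, by Lemma \ref{potential}(2) or (3) applied to $\Gamma-f$. Hence $D\leq(t+V)A+2B_a$, and \eqref{edge} gives
\[
tD-(D_b-D_a)=t(tA+2B_a)\geq\frac{t^2}{t+V}D\geq\frac{t^2}{2V}D .
\]
Now sum over the path and use the Cauchy--Schwarz inequality.
\end{proof}

\section{Taut graphs}

Taut graphs will take the place of folded graphs. The definition involves an integer $m$. We always assume that $m\geq m_0$, where the constant $m_0$ is chosen after the finitely many implied constants below. In particular, every error of size $O(\log m)$ is less than $m$.

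\begin{defn}
A compressed graph is \emph{taut} if:
\begin{enumerate}
\item[(T1)] it has at most $10m$ arcs;
\item[(T2)] every circuit has length at least $10m^{10}$;
\item[(T3)] $\|x,y\|\leq d(x,y)+m\,\nu(x,y)$ for all points $x,y$ in the development of each component.
\end{enumerate}
\end{defn}

Conditions (T2) and (T3) survive subdividing arcs and deleting arcs. Call an arc of a taut graph \emph{long} if its length is at least $m^9$. On each long arc choose a point nearest to the middle, and call it and its lifts \emph{gates}. Cutting the development at the gates divides it into closed \emph{pieces}.

Every circuit contains a long arc. So the other arcs form a forest in the skeleton, with at most one root in each tree. Hence a piece is either a tree with $O(m)$ edges, or a single lifted block with such trees attached. A route within a piece has at most $20m+3$ legs. Thus
\begin{equation}\label{piece}
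\|x,y\|\leq d(x,y)+m^3-4\delta\qquad\text{if $x$ and $y$ lie in one piece.}
\end{equation}

\begin{lma}\label{gates}
Let $\Gamma$ be connected and taut, and let $x,y\in\wt\Gamma$.
\begin{enumerate}
\item If $z$ is a gate on the route from $x$ to $y$, then $(x|y)_z\leq2\delta$.
\item $\|x,y\|\leq(1+m^{-5})\,d(x,y)+3m^3$.
\item $[x,y]$ lies within $O(\log m)$ of the union of the arcs and blocks on the route. In particular, $\wt\Gamma$ is $O(\log m)$-quasi-convex in $X$.
\item The deck group maps injectively to $G$.
\end{enumerate}
\end{lma}

\begin{proof}
We prove (1) by induction on the number of gates in the interior of the route, and may assume that $z\neq x,y$. Let $z^-$ and $z^+$ be the ends of the arc through $z$, with $z^+$ on the side of $y$. If $y$ lies between $z$ and $z^+$, then $(y|z^+)_z=d(z,y)$. Otherwise we claim that $(y|z^+)_z\geq m^9/3$. Let $z'$ be the next gate on the route, or $y$ if there is none. By \eqref{piece}, both $(z'|z^+)_z$ and $d(z,z')$ are at least $d(z,z^+)-m^3$. By induction, $(z'|y)_z\geq d(z,z')-2\delta$. The claim follows from the four point inequality. The same holds for $x$ and $z^-$. Now
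\[
0=(z^-|z^+)_z\geq\min\{(z^-|x)_z,(x|y)_z,(y|z^+)_z\}-2\delta .
\]
So one of $d(z,x)$, $(x|y)_z$ and $d(z,y)$ is at most $2\delta$, and (1) follows.

Suppose that the route passes through $j$ gates. By (1) and \eqref{piece}, we have $\|x,y\|\leq d(x,y)+(j+1)m^3$. Since $(j-1)(m^9-2)\leq\|x,y\|$, this gives (2).

By (1), $[x,y]$ passes within $3\delta$ of each gate on the route. So it lies within $O(1)$ of the geodesics joining consecutive points among $x$, these gates and $y$. Each of these geodesics closes up a polygon formed by $O(m)$ legs, so it lies within $O(\log m)$ of the other sides. Since blocks are $\kappa_0$-quasi-convex, (3) follows.

A non-trivial deck transformation that fixes a vertex of the Bass--Serre tree lies in the group of a block, and so has non-trivial image. Any other one has an axis, which crosses infinitely many gates. By (2) its orbits in $X$ are unbounded. This proves (4).
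\end{proof}

By (4), we can specify a point of $\wt\Gamma$ by its images in $\Gamma$ and in $X$. We shall build taut graphs by two operations. The first is \emph{attaching the hair $[q,x]$}, where $q\in\wt\Gamma$ and $x\in X$. This means subdividing $\Gamma$ at the image of $q$ if necessary, and adding an arc labelled $q^{-1}x$ from there to a new leaf.

\begin{lma}\label{hair}
Let $\Gamma$ be taut with at most $10m-2$ arcs, and let $Q$ be the development of a component. If $q\in Q$ and $d(x,q)\leq d(x,Q)+O(\log m)$, then attaching the hair $[q,x]$ gives a taut graph.
\end{lma}

\begin{proof}
Only (T3) needs proof. A new route that does not lie within one lift of the hair is an old route with a new leg at one or both ends. It suffices to show that the new legs add an error of $O(\log m)$. Every point $y$ of the hair satisfies $d(y,q)\leq d(y,Q)+O(\log m)$. So if there is one new leg, we apply Lemma \ref{geometry}(2).

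If there are two, then after translating we have $y\in[q,x]$ and $y'\in g[q,x]$, where $gQ=Q$ and $g\neq1$ by Lemma \ref{gates}(4). We must show that
\[
d(y,y')\geq d(y,q)+d(q,gq)+d(gq,y')-O(\log m).
\]
By Lemma \ref{geometry}(2), the Gromov products at $q$ and $gq$ are at most some $a=O(\log m)$. If $d(q,gq)>2a+2\delta$, we apply Lemma \ref{geometry}(1). Otherwise we use Lemma \ref{geometry}(3), which gives $d(x,gx)\geq2d(x,q)-O(\log m)$, and subtract $d(x,y)+d(gx,y')$ from both sides.
\end{proof}

The second operation joins two leaves.

\begin{lma}\label{glue}
Let $\Gamma$ be taut with fewer than $10m$ arcs. Suppose that two leaves lie on distinct arcs of length at least $10m^{10}$. Suppose also that the labels $g_1,g_2$ of these arcs, read from the leaves, satisfy $(g_1|g_2)_1=O(\log m)$. Then joining the leaves by an arc with trivial label gives a taut graph.
\end{lma}

\begin{proof}
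Every new circuit contains both arcs, so (T2) holds. A new route from $w_0$ to $w_{j+1}$ consists of old routes separated by $j$ lifts of the trivial arc, lying at points $w_1,\ldots,w_j$ of $X$.

Let $w$ be a lift of one of the leaves, let $o$ be the other end of its arc, and let $y$ be a point of the same old development. Either $y$ lies on this arc and $(y|o)_w=d(w,y)$, or the route from $w$ to $y$ crosses the gate of this arc. In the latter case $(y|o)_w\geq m^{10}$, by Lemma \ref{gates}(1) and the four point inequality. It follows that $d(w_{i-1},w_i)\geq m^{10}$ for $1<i\leq j$. Applying the four point inequality twice, as in the proof of Lemma \ref{gates}(1), we also get $(w_{i-1}|w_{i+1})_{w_i}=O(\log m)$ for $1\leq i\leq j$. By Lemma \ref{geometry}(1), the $j$ new legs add an error of $O(j\log m)$. This proves (T3).
\end{proof}

\section{Computing projections}

In this section we read compressed words in a taut graph. Geodesics only pass near such a graph, so we first build an automaton that follows them exactly.

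\begin{prop}\label{project}
There is a polynomial-time algorithm that, given a connected taut graph $\Gamma$, a position for $\wt\Gamma$ in $X$ and a point $x\in X$, computes a projection of $x$ to $\wt\Gamma$. Given a vertex of a block, it also decides whether $x$ lies in the group of $\Gamma$ at that vertex.
\end{prop}

\begin{proof}
The point of a geodesic $[t,t']$ at distance $(x|t')_t$ from $t$, rounded down, is a projection of $x$ to $[t,t']$. So we can project to any polynomially long list of arcs. Call the gates and the vertices of the lifted blocks \emph{posts}. If there are no posts, then $\wt\Gamma$ has at most $10m$ arcs and we are done.

In a piece containing a lifted block $Q$, let $\pi$ be a projection to $Q$. We choose it to be the identity on $Q$, and to be equivariant on vertices and gates. We first run the argument below in the case that $\Gamma$ is a single block, where $\pi$ is only needed on $Q$. This lets us compute $\pi$ in the general case.

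Fix a constant $r$ that is large compared with $\delta$ and $\kappa_0$, and then a constant $c$ that is large compared with $r$ and the error in $\pi$. Two posts $p,p'$ are \emph{neighbours} if they lie in a common piece and, in case this piece contains a block, $d(\pi p,\pi p')\leq c$. The stabiliser of a piece acts freely, with $O(m)$ orbits of vertices and gates outside the block. So each post has $O(m)$ neighbours, and we can list them.

\textbf{The automaton.} Let $K<G$ be the deck group and let $U$ be the set of points within $r$ of a post. The states are the $K$-orbits in $U$. Each is named by a post of $\Gamma$ and an element of length at most $r$. By Lemma \ref{gates}(2), distinct posts that are not in the same lifted block are at least $m^9/3$ apart. Posts in the same lifted block at distance at most $2r$ are joined in it by a path of length at most $2\lambda r$. So we can decide when two names give the same state. Whenever distinct points $y,y'$ lie within $r$ of neighbouring posts, we add a transition from $Ky$ to $Ky'$ labelled $\slex(y^{-1}y')$. There are polynomially many transitions.

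\textbf{Claim:} if $y\neq y'$ lie in $U$, then some prefix of $\slex(y^{-1}y')$ labels a transition leaving $Ky$.

Let $p$ and $p'$ be posts within $r$ of $y$ and $y'$. Suppose that no piece contains both, and let $z$ be the first gate after $p$ on the route to $p'$. Then $(p|p')_z\leq2\delta$, and $z$ is far from $p$ and $p'$, so $(y|y')_z\leq4\delta$. Hence $[y,y']$ passes within $5\delta$ of $z$ at a point other than $y$. We replace $y'$ and $p'$ by this point and $z$.

So we may assume that $p$ and $p'$ share a piece. If they are neighbours, we are done. Otherwise the piece contains a block $Q$, and $d(\pi p,\pi p')>c$. Let $s\in[\pi p,\pi p']$ be at distance $\lfloor c/2\rfloor$ from $\pi p$. By Lemma \ref{geometry}(2), $s$ is far from both $[y,\pi p]$ and $[y',\pi p']$. So it is within $2\delta$ of a point of $[y,y']$ other than $y$. It is also within $\kappa_0$ of a vertex of $Q$, and this vertex is a neighbour of $p$. This proves the claim.

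Transitions from a state that have the same label have the same target, and we keep one of them. We discard every transition whose label has a proper prefix labelling another transition from the same state. The claim remains true. Using longest common prefixes, we arrange the remaining labels at each state into a tree, with new states at the branch points. The result is a CDFA, in which we make the original states final.

Let $p_0$ be a post, and run the CDFA from $Kp_0$ on $\slex(p_0^{-1}x)$. Every accepted prefix ends in $U$. By the claim and induction, the longest one ends at the last point $y$ of $[p_0,x]$ in $U$. Theorem \ref{prefix} finds $y$. Applying it again with one final state at a time, we find the state $Ky$, and hence a post $p$ within $r$ of $y$. For membership, we place the given vertex at $p_0=1$ and check whether $y=x$ and $Ky=Kp_0$.

\textbf{The projection.} If $\Gamma$ is a single block, then $[p_0,x]$ passes within $r$ of a point of $\wt\Gamma$ nearest to $x$. So $p$ is a projection of $x$.

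In general, we show that it suffices to project to the one or two pieces containing $p$. Let $q\in\wt\Gamma$ lie outside them, and let $z$ be the first gate after $p$ on the route to $q$. Then $(p|q)_z\leq2\delta$. If $(x|q)_z>3\delta$, then $(p|x)_z\leq3\delta$, and so $(y|x)_z\leq4\delta$. Then $[y,x]$ passes within $5\delta$ of $z$ after leaving $y$, contrary to the choice of $y$. Hence $(x|q)_z\leq3\delta$, and $d(x,q)\geq d(x,z)-6\delta$.

A piece without a block is a list of $O(m)$ arcs or parts of arcs. In a piece with a block, we compare $\pi x$ with the projections to those arcs or parts of arcs having an end $t$ with $d(\pi t,\pi x)\leq c$. There are $O(m)$ of these. On any other one, both ends $t$ satisfy $(x|t)_{\pi x}=O(1)$, by Lemma \ref{geometry}(2) and the four point inequality. By thinness the same is true of each of its points $q$, so $d(x,q)\geq d(x,\pi x)-O(1)$.

The answer is obtained from the input by a number of operations from Lemma \ref{storage} that is polynomial in $m$.
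\end{proof}

\section{Converting a compressed graph to a taut graph}

\subsection{One round}

Call a circuit \emph{small} if all its arcs have length less than $m^{15}$. We write $D(\Gamma)$ for the potential of the skeleton. The idea is to rebuild $\Gamma$ as a taut graph, inserting its arcs from shortest to longest. If an arc cannot be inserted, then we find a small circuit or we lower the potential.

\begin{prop}\label{round}
Let $\Gamma$ be a connected compressed graph with at least one block and no small circuit. Suppose that its skeleton has at most $m$ vertices and at most $m$ edges. In polynomial time we can compute an equivalent graph $\Gamma'$, with at most $12m$ arcs, for which one of the following holds:
\begin{enumerate}
\item[(a)] $\Gamma'$ is taut;
\item[(b)] $\Gamma'$ has a small circuit, and $\vol\Gamma'\leq5\vol\Gamma$;
\item[(c)] $\vol\Gamma'\leq\vol\Gamma$, and $D(\Gamma')\leq\bigl(1-\frac{1}{1000m^3}\bigr)D(\Gamma)$.
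\end{enumerate}
\end{prop}

\begin{proof}
Order the arcs by increasing length. Let $\Delta_i$ consist of all the vertices and blocks together with the first $i$ arcs. Call a component $\Delta$ of $\Delta_i$ \emph{essential} if its skeleton contains a root or a cycle.

For each component $\Delta$ we maintain a connected taut graph $\Lambda$ without leaves, which we call its \emph{spine}. We also maintain an arc, called a \emph{tether}, from $\Lambda$ to each vertex of $\Delta$ outside the blocks. We require that $\Lambda$ with its tethers be equivalent to $\Delta$ relative to the vertices of $\Delta$. The spine of an inessential component is a point, which we may put at any of its vertices. The spines for $\Delta_i$ will have at most $5i$ arcs in all. For $i=0$ they are the blocks and the remaining vertices. If we reach the last $i$, then the spine gives outcome (a).

\textbf{Models.} Let $\Delta$ be essential. Treat the tethers one at a time. Slide the foot of each one to a projection of its tip onto the development of the graph formed by $\Lambda$ and the tethers already treated. By Proposition \ref{project} and Lemma \ref{hair}, we obtain a taut graph $M$, the \emph{model} of $\Delta$. Its core is a subdivision of $\Lambda$, and its leaves are vertices of $\Delta$. The models have at most $7m$ arcs in all.

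The equivalence gives a homotopy equivalence from the skeleton of $\Delta$ to that of $M$, relative to the roots and the vertices of $\Delta$. We may take the image of each arc $f$ to be the image of a route whose ends are $\ell(f)$ apart in $X$. By Lemma \ref{gates}(2),
\begin{equation}\label{lipschitz}
\text{each arc $f$ is sent to a path of length at most }(1+m^{-5})\ell(f)+3m^3 .
\end{equation}
The map is onto, since its image carries the fundamental group and contains all the leaves and roots.

\textbf{The next arc.} Let $e$ be the next arc, with ends $u,v$ and length $\ell$. Suppose first that $e$ joins two distinct components, one of them inessential. We slide the tethers of that component across $e$ to the spine of the other, and continue.

Otherwise $\Delta_{i+1}$ contains a circuit, so $\ell\geq m^{15}$. Now let $\Delta$ be the union of the one or two components meeting $e$. Let $\Lambda$ and $M$ be the unions of their spines and of their models. If $\Delta$ is inessential, put $\Lambda$ at $u$ and let $M=\Delta$. Let $\Gamma_1$ be $\Gamma$ with $\Delta$ replaced by $M$. Since $\vol\Delta\leq m\ell$, we deduce from \eqref{lipschitz} that
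\begin{equation}\label{volume}
\vol M\leq\vol\Delta+2m^{-4}\ell\leq2m\ell .
\end{equation}
By \eqref{lipschitz} and Lemmas \ref{monotone} and \ref{stable},
\begin{equation}\label{loss}
D(\Gamma_1)\leq(1+m^{-5})^m\exp(6m^{-10})\,D(\Gamma)\leq(1+3m^{-4})\,D(\Gamma).
\end{equation}

Lift $e$ to a geodesic in $X$, whose ends we again call $u$ and $v$. This positions a development of a component of $M$ at each end. Let $Q$ and $Q'$ be the developments of spines inside these. Let $x_0\in Q'$ be the point reached from $v$ by the path in $M$ to the spine. Compute a projection $p$ of $x_0$ to $Q$, and then a projection $x$ of $p$ to $Q'$. Put $b=d(p,x)$. Then
\begin{equation}\label{bridge_upper}
b\leq d(x_0,Q)+O(1)\leq\ell+2\vol M+O(1).
\end{equation}
By Lemma \ref{geometry}(2), we have $b+d(x,x_0)\leq d(p,x_0)+O(\log m)$. Also $d(p,x_0)\leq d(x_0,x)+d(x,Q)+O(1)$. Therefore
\begin{equation}\label{bridge}
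d(x,Q)\geq b-O(\log m)\qquad\text{and}\qquad d(p,Q')\geq b-O(1).
\end{equation}

\textbf{Case 1:} $b\geq m^{11}$.

Slide $e$ so that it becomes $[p,x]$, and let $z$ be a point of it nearest to the middle. By \eqref{bridge} and Lemma \ref{hair}, attaching the hair $h_1=[p,z]$ to $\Lambda$ gives a taut graph. Let $Q''\supset Q'$ be the development of the appropriate component of this graph. It is either $Q'$, or $Q'$ together with the lifts of $h_1$. Compute a projection $y$ of $z$ to $Q''$, and attach the hair $h_2=[y,z]$, of length $t$ say. The graph is still taut. Finally, join the tips of $h_1$ and $h_2$ by an arc with trivial label. These new arcs are obtained from $e$ by our moves, and they may replace $e$ either in $\Gamma_1$ or in the graph formed by $\Lambda$, its tethers and $e$.

Since $x\in Q''$, Lemma \ref{geometry}(2) gives $d(z,y)+d(y,x)\leq d(z,x)+O(\log m)$. Together with \eqref{bridge}, this implies that
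\[
(p|y)_z=O(\log m)\qquad\text{and}\qquad d(y,Q')=b/2-t+O(\log m).
\]
If $y\in Q'$, then $t=b/2+O(\log m)$, and $h_1$ has not been subdivided. Otherwise $y$ lies on a lift of $h_1$. By \eqref{bridge} its distance from the foot of this lift is $d(y,Q')+O(\log m)$, so its distance from the tip is $t+O(\log m)$. In both cases the last segment of $h_1$ has length $t+O(\log m)$.

If $t\geq m^{11}/4$, then Lemma \ref{glue} applies. We obtain a taut graph with at most five more arcs than $\Lambda$. After sliding the tethers out of the way and deleting leaves, it is a spine for $\Delta\cup e$, and we continue with the next arc.

If $t<m^{11}/4$, then $y\notin Q'$. So $h_2$, the trivial arc and the last segment of $h_1$ form a small circuit. We make the replacement in $\Gamma_1$. The new arcs have total length at most $b+O(\log m)$, so \eqref{volume} and \eqref{bridge_upper} give outcome (b).

\textbf{Case 2:} $b<m^{11}$ and $\Delta$ is inessential.

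Sliding $e$ to $[p,x]$ turns it into a loop of length $b$ at $u$. This gives outcome (b).

\textbf{Case 3:} $b<m^{11}$ and the components of $\Delta$ are essential.

Let $A$ be the union of $Q$ and the arcs leading from $u$ to $Q$. Define $A'$ from $v$ and $Q'$ in the same way. By Lemma \ref{gates}(3), the geodesics $[u,p]$ and $[v,x]$ lie within $O(\log m)$ of $A$ and $A'$ respectively. Let $w\in[u,v]$ be at distance $\lfloor(v|p)_u\rfloor$ from $u$. It is within $O(1)$ of both $[u,p]$ and $[v,p]$, and hence within $m^{11}+O(1)$ of $[v,x]$. Compute projections $p'$ and $q'$ of $w$ to $A$ and $A'$. Then $d(w,p')+d(w,q')\leq2m^{11}$.

Subdivide $M$ at $p'$ and $q'$. Let $\Gamma'$ be obtained from $\Gamma_1$ by sliding $e$ to $[p',q']$. Its new length is $t\leq2m^{11}\leq m^{-3}\ell$. So $\vol\Gamma'\leq\vol\Gamma$ by \eqref{volume}.

In the skeleton of $M$, the vertex $p'$ is below $u$ and $q'$ is below $v$. Let $s_1$ and $s_2$ be the corresponding distances, and put $s=s_1+s_2$. By Lemma \ref{gates}(2),
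\[
s\leq(1+m^{-5})(\ell+2m^{11})+6m^3\leq(1+m^{-3})\ell .
\]
Write $D,D_u,\ldots$ for the potentials of $\Gamma_1-e$. We apply Lemma \ref{gain} twice, with $\mu=10m$ and $V=2m\ell$, and use $s_1^2+s_2^2\geq s^2/2$. By \eqref{edge},
\[
D(\Gamma')=tD+D_{p'}+D_{q'}\leq D_u+D_v+\Bigl(t+s-\frac{s^2}{80m^2\ell}\Bigr)D .
\]
The last bracket increases with $s$ in the relevant range. So it is at most
\[
\ell+\frac{2\ell}{m^3}-\frac{\ell}{80m^2}\leq\ell-\frac{\ell}{100m^2}.
\]
On the other hand, $D(\Gamma_1)=\ell D+D_u+D_v\leq5m\ell D$ by Lemma \ref{potential}(3). Hence
\[
D(\Gamma')\leq D(\Gamma_1)-\frac{\ell D}{100m^2}\leq\Bigl(1-\frac1{500m^3}\Bigr)D(\Gamma_1).
\]
With \eqref{loss}, this gives outcome (c).

The whole round computes $O(m^2)$ projections. So it uses a number of operations from Lemma \ref{storage} that is polynomial in $m$.
\end{proof}

\subsection{The algorithm}

To \emph{absorb} a small circuit, we spell out its arcs as words, writing a trivial label as $aa^{-1}$ for a letter $a$. Together with the blocks that they meet, they form a connected $\Sigma$-graph $Z$. We replace $Z$ by the block returned by the completion procedure, and reattach the other arcs at the images of their ends. This preserves the group of the graph and does not increase its volume.

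To \emph{tidy} a graph, we repeatedly delete leaves and merge the two arcs at any non-root vertex of valence two. This increases neither the volume nor, by Lemma \ref{potential}(1), the potential.

\begin{alg}\label{algorithm}
The input is $k$ elements of $G$, given by SLPs. Let $m=\max\{m_0,6k+4\}$. Let $\Gamma$ consist of a one-vertex block, the \emph{base}, with $k$ loops labelled by these elements.
\begin{enumerate}
\item While $\Gamma$ has a small circuit, absorb one.
\item Tidy $\Gamma$. If it now has a small circuit, return to step (1).
\item Replace $\Gamma$ by the graph given by Proposition \ref{round}. In outcome (a), stop. Otherwise return to step (1).
\end{enumerate}
\end{alg}

\begin{thm}\label{main}
Let $G$ be a torsion-free hyperbolic group with a completion procedure of cost $T$. Suppose that $w,w_1,\ldots,w_k\in G$ are given by SLPs of total size $n$, and let $H=\langle w_1,\ldots,w_k\rangle$. Then we can do the following in time polynomial in $n+T(O(k^{17}))$:
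\begin{enumerate}
\item compute a taut graph whose group is $H$;
\item write $H$ as a free product of a free group and conjugates of the groups of its blocks;
\item decide whether $w\in H$.
\end{enumerate}
The completion procedure is only called on graphs whose groups are $k$-generated and conjugate into $H$.
\end{thm}

\begin{proof}
We run Algorithm \ref{algorithm}. The group of $\Gamma$ at the image of the base is always $H$. Let $\beta$ be the first Betti number of the skeleton and $\rho$ the number of roots. Our moves preserve both. Absorbing a cycle lowers $\beta$ by one and raises $\rho$ by at most one. Absorbing a path preserves $\beta$ and lowers $\rho$. So $2\beta+\rho$, which starts at $2k+1$, falls at each absorption, and there are at most $2k$ absorptions. Similarly, the sum of $\beta$ and the ranks of the groups of the blocks never exceeds $k$. This proves the last assertion.

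In a tidy graph all non-root vertices have valence at least three. So its skeleton has at most $3\beta+3\rho-3\leq m-1$ edges, and Proposition \ref{round} applies in step (3). Each absorption adds at most $12m^{16}$ edges to the blocks. So the calls to the completion procedure form a run adding at most $4m^{17}$ edges.

The volume starts at $2^{O(n)}$. It increases only in outcome (b), which is followed by an absorption. So it is always at most $5^{2k}\cdot2^{O(n)}=2^{O(n)}$. At the start of step (3) we therefore have
\[
1\leq D(\Gamma)\leq(\vol\Gamma+2)^m=2^{O(mn)} .
\]
For the lower bound, extend the arcs of length zero to a spanning forest with exactly one root in each tree, and let every other vertex choose the edge towards its root. It follows that outcome (c) occurs $O(m^4n)$ times between consecutive absorptions. Hence there are $O(m^5n)$ rounds in all, and Lemma \ref{storage} shows that the labels have polynomial size throughout. This proves (1). Part (2) follows from Lemma \ref{gates}(4), and part (3) from Proposition \ref{project}.
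\end{proof}

\section{Completion procedures}\label{completions}

It remains to supply completion procedures. First we deal with finite extensions.

\begin{lma}\label{finite_index}
Let $G_0$ have finite index $j$ in a finitely generated group $G$. An instance of the fully compressed membership problem for $G$ with $k$ generators reduces in polynomial time to one for $G_0$ with at most $jk$ generators.
\end{lma}

\begin{proof}
We can compute the permutation of the cosets $G_0\backslash G$ induced by each non-terminal. This gives the $H$-orbit of the trivial coset, a transversal for it, and at most $jk$ Schreier generators for $H\cap G_0$, all as short products of the input generators. If $G_0w$ is not in the orbit, then $w\notin H$. Otherwise $w\in H$ if and only if $wt^{-1}\in H\cap G_0$, where $t$ is the corresponding element of the transversal. Reidemeister--Schreier rewriting turns these SLPs into SLPs over generators of $G_0$, using one copy of each non-terminal for each coset.
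\end{proof}

\subsection{Surface groups and small cancellation groups}

\begin{defn}\label{sparse}
A finite presentation is \emph{sparse} if its relators are cyclically reduced, none is a proper power, and the following hold for some $\omega\geq2$. Each generator occurs at most $\omega$ times in all in the relators, counting both signs. Each small cancellation piece of a relator $r$ has length less than $|r|/(3\omega)$.
\end{defn}

A sparse presentation is $C'(1/6)$, so it defines a torsion-free hyperbolic group. The following is the perimeter method of McCammond and Wise \cite{mw_perimeter}. We include the argument because we need a bound over a whole run.

\begin{prop}\label{perimeter}
A group with a sparse presentation has a completion procedure of polynomial cost.
\end{prop}

\begin{proof}
Let $\lambda\geq1$ bound the lengths of the relators. Call a word $u$ \emph{large} if some $uv$ is a cyclic conjugate of a relator $r$ or its inverse, with $|v|<|r|/\omega$. The procedure first folds $Z$. Suppose that some path labelled by a large word $u$ does not extend to a closed path labelled $uv$. Then we attach a path labelled $v$ to close it up, identifying its ends if $v$ is empty, and fold again. We repeat this for as long as possible. The group does not change.

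Consider pairs consisting of an edge and an occurrence of its generator in a relator $r$. A pair is \emph{missing} if no closed path labelled $r$ crosses that edge at that occurrence. Let $P$ be the number of missing pairs. Folding does not increase $P$. The edges of an attached path add at most $\omega|v|<|r|$ pairs. The new closed path accounts for $|r|$ pairs, and none of these was accounted for before, because the graph was folded. So each attachment lowers $P$ and adds at most $\lambda$ edges. Adding any other edge raises $P$ by at most $\omega$. Hence a run that adds $N$ edges makes at most $\omega N$ attachments, involves graphs of size $O(N)$, and takes polynomial time.

We check that the output is a block. Let $\gamma$ be a shortest path with given endpoints and value, and let $\sigma$ be a geodesic word for this value. Neither word contains a cancelling pair or a large subword. Take a disc diagram of least area with boundary $\gamma\sigma^{-1}$. By \cite[Theorem 9.4]{mw_fans}, it is a single cell, or it is a ladder with a spur or shell at each end, or it contains at least three spurs or shells. Here a shell is a $2$-cell whose boundary consists of an outer path on the boundary of the diagram and at most three pieces.

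The outer path of a shell is large. So every spur or shell has one of the two common endpoints of $\gamma$ and $\sigma$ in the interior of its outer path. This rules out the third alternative. It also shows that in a ladder, $\gamma$ and $\sigma$ run along opposite sides. Every edge that is not on a $2$-cell lies on $\sigma$. Every $2$-cell has an edge on $\sigma$, since otherwise all but at most two pieces of its boundary would form a subpath of $\gamma$. Thus $|\gamma|\leq\lambda|\sigma|$.
\end{proof}

\begin{cor}\label{cor_P}
The fully compressed subgroup membership problem is in P for every closed hyperbolic surface group and every finitely generated Fuchsian group. More generally, it is in P for every group with a finite index subgroup that has a sparse presentation.
\end{cor}

\begin{proof}
The general statement follows from Theorem \ref{main}, Lemma \ref{finite_index} and Proposition \ref{perimeter}. The groups in the first statement have a finite index subgroup that is free, or is the group of a closed orientable surface of genus $g\geq2$. The standard presentation of the latter has one relator, of length $4g\geq8$, and pieces of length one. So it is sparse with $\omega=2$.
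\end{proof}

\subsection{Locally quasi-convex groups and 3-manifold groups}

Given generators of a subgroup $K$ of a hyperbolic group, an algorithm of Kapovich \cite{kapovich_96} halts if and only if $K$ is quasi-convex, and then returns a quasi-convexity constant. With this constant, membership in $K$ is decidable; see also \cite{kmw}.

\begin{prop}\label{quasiconvex}
Every torsion-free hyperbolic group has a completion procedure, with $\lambda=16\delta+1$, that halts whenever the group of $Z$ is quasi-convex.
\end{prop}

\begin{proof}
Let $K$ be the group of $Z$, and let $Q_0\subset X$ be the preimage of the image of $Z$ in $K\backslash X$. It lies within the diameter of $Z$ of $K$, so we can compute $\kappa$ such that $Q_0$ is $\kappa$-quasi-convex. Let $Q_1$ be the union of all geodesics of length at most $100(\kappa+\delta)$ with both ends in $Q_0$.

Every geodesic with ends in $Q_0$ lies within $2\delta$ of $Q_1$. Indeed, given a point on it, move $10(\kappa+\delta)$ in each direction, or as far as the end, and join nearby points of $Q_0$. The union of all geodesics with ends in $Q_0$ is $2\delta$-quasi-convex. So $Q_1$ is $4\delta$-quasi-convex.

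Let $Q$ be the full subgraph on the $4\delta$-neighbourhood of $Q_1$. Two vertices of $Q$ at distance $t\geq1$ are joined in $Q$ by a path of length at most $t+16\delta\leq\lambda t$. So the finite graph $K\backslash Q$ is a block with group $K$. We can construct it since membership in $K$ is decidable.
\end{proof}

\begin{cor}\label{cor_FPT}
Let $G$ be a virtually torsion-free, locally quasi-convex hyperbolic group, or the fundamental group of a closed hyperbolic $3$-manifold. There is a computable function $f$ such that the fully compressed subgroup membership problem for $G$ is solvable in time $(n+f(k))^{O(1)}$.
\end{cor}

\begin{proof}
In the first case we may assume that $G$ is torsion-free, by Lemma \ref{finite_index}. The procedure of Proposition \ref{quasiconvex} always halts. There are finitely many runs that add at most $N$ edges, and we can simulate them all. So its cost is finite and computable, and Theorem \ref{main} applies.

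In the second case $G$ is torsion-free and hyperbolic. By tameness \cite{agol,calegari_gabai} and the covering theorem \cite{canary}, a finitely generated subgroup $K<G$ that is not quasi-convex contains the finitely generated kernel of an epimorphism $\varphi\colon G_0\to\Z$, where $G_0$ has finite index in $G$. If $K$ contains such a kernel, a search will verify this. We enumerate $G_0$, $\varphi$, an element $t$ with $\varphi(t)=1$ and a finite set $F\subset K\cap\ker\varphi$. For each, we look for proofs that $F\cup\{t\}$ generates $G_0$ and that $t$ normalises $\langle F\rangle$. These facts imply that $\langle F\rangle=\ker\varphi$.

At each call to the completion procedure, we run this search in parallel with Proposition \ref{quasiconvex}. One of the two halts. As before, the time taken is bounded by a computable function of $k$. If the search never halts first, then Theorem \ref{main} gives the answer. If it does, we abandon Algorithm \ref{algorithm} and conjugate the input by the value of a path from the base to $Z$. Now $H$ contains $\ker\varphi$, so $H\cap G_0=\varphi^{-1}\varphi(H\cap G_0)$. After the reduction in Lemma \ref{finite_index}, we evaluate $\varphi$ on each SLP in binary, and decide membership by computing a greatest common divisor. This takes time polynomial in $n$ and the size of the description of $G_0$ and $\varphi$.
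\end{proof}

\end{document}
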